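\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\numberwithin{equation}{section}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Ev}{\mathcal{E}}
\newcommand{\Nb}{\mathcal{N}}
\newcommand{\cg}{\chi^{\mathrm{grp}}}

\begin{document}

\title[The Diameter of a Random Cover]{The Diameter of a Random Cover of a Hyperbolic Surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a closed orientable hyperbolic surface with fundamental group $\Gamma$. A uniformly random $\phi\in\Hom(\Gamma,S_n)$ defines an $n$-sheeted cover $X_\phi$ of $X$. How far apart can two points of $X_\phi$ be?

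We show that the diameter of $X_\phi$ is $\log n+(\log\log n)^{1+o(1)}$ with probability tending to one. Thus almost every cover has asymptotically the smallest diameter that its area allows. We also find the limiting distribution of the distance between two random points, which is $\log n+O(1)$. The proofs rest on the asymptotic independence of the events that different long geodesic arcs lift to arcs between prescribed points, and on a resampling of the cover along long closed curves.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Fix a closed connected orientable hyperbolic surface $X$ of genus $g\geq2$, and write its fundamental group as
\[
\Gamma=\langle a_1,b_1,\dots,a_g,b_g\mid R\rangle,\qquad R=[a_1,b_1]\cdots[a_g,b_g],
\]
where $[a,b]=aba^{-1}b^{-1}$. Every $\phi\in\Hom(\Gamma,S_n)$ determines an $n$-sheeted cover $X_\phi$ of $X$, which inherits the hyperbolic metric. We choose $\phi$ uniformly and write $\PP_n$ and $\E_n$ for probability and expectation. An event holds a.a.s.\ if its probability tends to $1$ as $n\to\infty$. Points in different components of $X_\phi$ are at infinite distance.

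The area of $X_\phi$ is $4\pi(g-1)n$, and a ball of radius $r$ has area at most $\pi e^r$. Every cover therefore satisfies
\[
\diam X_\phi\geq\log n+\log(4g-4).
\]
This suggests the following question.

\begin{question}\label{q}
What is the diameter of a random cover of $X$? In particular, is it $(1+o(1))\log n$ a.a.s.?
\end{question}

\subsection{Recent Progress}
For graphs the answer is classical. Bollob\'as and Fernandez de la Vega \cite{BV} proved that a random $d$-regular graph on $n$ vertices has diameter $\log_{d-1}n+\log_{d-1}\log n+O(1)$. Their argument reveals the graph one edge at a time.

Explorations of this kind also apply to surfaces glued freely from pieces. Using random gluings of pairs of pants, Budzinski, Curien and Petri \cite{BCP1} showed that the least diameter of a closed hyperbolic surface of genus $h$ is $(1+o(1))\log h$. They also showed that random Bely\u{\i} surfaces have diameter $(2+o(1))\log h$ \cite{BCP2}. See \cite{Mat} for another glued model, \cite{Mir} for a logarithmic bound in the Weil--Petersson model, and \cite{CL} for the minimal diameter problem among finite covers. For covers of a closed surface, the relation $R$ makes the gluings dependent, and these explorations do not apply.

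The local geometry of $X_\phi$ is nevertheless well understood. Magee and Puder \cite{MP} found the limiting expected number of fixed points of $\phi(\gamma)$. Puder and Zimhoni \cite{PZ} found its limiting distribution and proved pairwise asymptotic independence. Maoz \cite{Mao} proved that the short cycle counts of any fixed family of distinct primitive closed geodesics converge jointly to independent Poisson variables.

On the global side, after the bound $\frac3{16}-o(1)$ of \cite{MNP}, Magee, Puder and van Handel \cite{MPvH} proved that a.a.s.\ $X_\phi$ has no new Laplace eigenvalue below $\frac14-o(1)$. Hide, Macera and Thomas \cite{HMT} gave a polynomial rate; see \cite{Pe} for a survey. As Golubev and Kamber \cite{GK} showed, a nearly optimal spectral gap is the main input needed to put \emph{most} pairs of points within distance $(1+o(1))\log n$. For the diameter this method loses a factor of two. A spectral gap alone should not be expected to remove the loss, since there are Ramanujan graphs whose diameter is at least $\frac43-o(1)$ times the volume bound \cite{Sa}. To our knowledge, the leading constant in Question \ref{q} was not known for any closed $X$.

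\subsection{Main Results}
Our main theorem answers Question \ref{q}.

\begin{thm}\label{main}
There is a constant $A=A(X)$ such that a.a.s.
\[
\log\log n-\log\log\log n-A\ \leq\ \diam X_\phi-\log n\ \leq\ A\log\log n\cdot\log\log\log n .
\]
\end{thm}

By analogy with graphs we expect the middle quantity to be $\log\log n+O(1)$, but we do not prove this.

We also describe the whole distance distribution, including part of its tail. Let $\nu_\phi(\ell)$ be the proportion, with respect to area, of pairs of points of $X_\phi$ at distance greater than $\ell$.

\begin{thm}\label{dist}
There is $c=c(X)>0$ such that if $\ell=\ell(n)$ satisfies
\[
\frac1{\log n}\leq\frac{e^\ell}{n}\leq\frac{c\log n}{\log\log n},
\]
then, in probability,
\[
\nu_\phi(\ell)\cdot\exp\left(\frac{e^\ell}{4(g-1)n}\right)\longrightarrow1 .
\]
\end{thm}

The following two corollaries are immediate.

\begin{cor}\label{gumbel}
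Let $x,y$ be independent uniform points of $X_\phi$. For every $s\in\mathbb R$,
\[
\lim_{n\to\infty}\PP_n\bigl[d(x,y)>\log n+s\bigr]=\exp\left(-\frac{e^s}{4(g-1)}\right).
\]
\end{cor}

\begin{cor}\label{arith}
In every genus $h$ there is a closed arithmetic hyperbolic surface whose diameter is at most $\log h+(\log\log h)^{1+o(1)}$ as $h\to\infty$.
\end{cor}

For example, let $X$ have genus $2$. Whatever its hyperbolic structure, the median distance in a typical $n$-sheeted cover is $\log n+\log(4\log2)+o(1)$. The diameter exceeds this median by $(\log\log n)^{1+o(1)}$.

\subsection{General Motivation and Asymptotic Independence}
We start from the mechanism behind the independence theorem of \cite{Mao}. There, a joint moment is written as the expected number of lifts of a union of loops, and is expanded over a resolution. The terms of maximal Euler characteristic keep different loops apart. The leading coefficient is therefore multiplicative, and the moments become those of independent Poisson variables.

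We use this mechanism for arcs. About $n$ geodesic arcs of length $\log n+O(1)$ join two given points of $X$. Each lifts to an arc between two prescribed points of $X_\phi$ with probability about $1/n$, and independence of these events would give Theorem \ref{dist}. Two difficulties arise. The arcs grow with $n$, so the estimates must be uniform. Also, high moments of the number of arcs diverge, because of rare covers in which the two points lie in a small component. We handle the first with the polynomial method of \cite{CGTV,MPvH}. We avoid the second by an inclusion--exclusion formula involving only disjoint simple arcs.

The diameter requires control of every pair of points. For this we cut $X_\phi$ along a few long closed lifts of $a_1$ and reglue with independent random twists. This preserves the uniform measure and most short paths. It also creates short paths between the exceptional pairs.

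\subsection{Overview of the Paper}
Section \ref{bk} collects the results that we quote. Section \ref{secdist} proves Theorem \ref{dist} and the lower bound in Theorem \ref{main}, assuming an independence statement, Lemma \ref{key}. Section \ref{secupper} proves the upper bound. Lemma \ref{key} is proved in Section \ref{seckey}.

Throughout, $\Lambda=\log n$ and $n$ is large. Implied constants depend only on $X$ unless indicated otherwise.

\section{Background}\label{bk}
\subsection{Covers of \texorpdfstring{$X$}{X}}
Write $X=\Gamma\backslash\HH$ and $[n]=\{1,\dots,n\}$. Permutations act on the right. The cover $X_\phi$ is the quotient of $[n]\times\HH$ by $(i\phi(\gamma),z)\sim(i,\gamma z)$.

Fix a fundamental $4g$-gon for our presentation, and call its translates \emph{tiles}. Then $X_\phi$ consists of $n$ labeled tiles. Fix $o\in\HH$, let $o_i\in X_\phi$ be the image of $(i,o)$, and put $\|\gamma\|=d(o,\gamma o)$. We have
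\begin{equation}\label{metric}
d(o_i,o_j)=\min\{\|\gamma\|:i\phi(\gamma)=j\}.
\end{equation}
Every point of $X_\phi$ is within $O(1)$ of some $o_i$. The word length of $\gamma$ is comparable to $\|\gamma\|$.

An \emph{arc} is a geodesic path, which may intersect itself. By the hyperbolic lattice point theorem \cite{LP}, there is $\kappa>0$ such that, uniformly in $p,q\in X$,
\begin{equation}\label{lattice}
\#\{\text{arcs from $p$ to $q$ of length}\leq\ell\}=\frac{e^\ell}{4(g-1)}\bigl(1+O(e^{-\kappa\ell})\bigr).
\end{equation}

\subsection{Subcovers and Resolutions}
The $4g$-gon gives $X$ a CW-structure with one vertex, and covers of $X$ inherit it. A \emph{subcover} is a subcomplex of a cover, possibly infinite or disconnected. Morphisms of subcovers are combinatorial maps commuting with the projections to $X$.

For a compact subcover $Z$, let $\E_Z^{\mathrm{emb}}(n)$ be the expected number of injective morphisms $Z\to X_\phi$. Each component of $Z$ lifts to the cover of $X$ associated with the image of its fundamental group. Let $W(Z)$ be the disjoint union of these covers. It is a surface of finite type in which $Z$ is embedded. We set $\cg(Z)=\chi(W(Z))$.

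\begin{defn}
A \emph{resolution} of a subcover $Y$ is a family of morphisms $f:Y\to Z_f$ such that each morphism from $Y$ to a cover of $X$ factors in exactly one way as some $f$ followed by an embedding.
\end{defn}

The next statement combines Theorems 2.6, 3.11 and 3.12 of \cite{PZ}, which build on \cite{MP}.

\begin{thm}\label{res}
For every compact subcover $Z$ there is a number $a_0(Z)$ with
\[
\E^{\mathrm{emb}}_Z(n)=n^{\cg(Z)}\bigl(a_0(Z)+O_Z(1/n)\bigr).
\]
Given $\chi_0\in\mathbb Z$, every compact subcover $Y$ has a finite resolution in which each $Z_f$ is compact, $f(Y)$ meets every component of $Z_f$, and $a_0(Z_f)=1$ whenever $\cg(Z_f)\geq\chi_0$.
\end{thm}

\subsection{Characters}
For $\lambda\vdash n$, let $\chi_\lambda$ be the corresponding irreducible character, $d_\lambda$ its degree, and $\lambda'$ the conjugate partition. Put $\zeta_n(s)=\sum_\lambda d_\lambda^{-s}$. By \cite{LS}, we have $\zeta_n(s)=2+O_s(n^{-s})$ for $s>0$, and $\#\Hom(\Gamma,S_n)=n!^{2g-1}\zeta_n(2g-2)$.

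Let $\E$ denote expectation over $2g$ independent uniform permutations, one for each generator. Expanding the indicator of $R=1$ in characters gives, for any function $T$ of these permutations,
\begin{equation}\label{fourier}
\E_n[T]=\frac1{\zeta_n(2g-2)}\sum_{\lambda\vdash n}d_\lambda\,\E[T\chi_\lambda(R)].
\end{equation}
We also need the following facts; see \cite[Section 2]{MS}.

\begin{lem}\label{char}
\begin{enumerate}
\item If $\lambda'_1\leq\lambda_1\leq3n/4$ and $n$ is large, then $d_\lambda\geq2^{n/8}$. If $\lambda_1=n-b\geq n/2$, then $d_\lambda\geq\binom{n-b}{b}$.
\item For $\mu\vdash b$ and $n\geq2b$, the value $\chi_{(n-b,\mu)}(\sigma)$ is a linear combination of products $\prod_j\#\mathrm{Fix}(\sigma^{i_j})$ with $\sum_ji_j\leq b$. The coefficients do not depend on $n$.
\end{enumerate}
\end{lem}

Part (2) is usually stated with cycle counts. M\"obius inversion converts it to this form.

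\section{The Proof of Theorem \ref{dist} and its Corollaries}\label{secdist}
Let $P,Q\subseteq X$ be disjoint sets of one or two points each. Call the pair \emph{admissible} if no arc from $P$ to $Q$ has a point of $P\cup Q$ in its interior. Almost every pair is admissible. Let $\A$ be the set of arcs from $P$ to $Q$ of length at most $\ell$, and put $M=|\A|/n$.

Lift each point of $P\cup Q$ to $X_\phi$, independently and uniformly, to get sets $\hat P,\hat Q$. We include this choice in $\PP_n$ and $\E_n$. Let $N_j$ be the number of sets of $j$ simple arcs from $\hat P$ to $\hat Q$ that have length at most $\ell$ and pairwise disjoint interiors. In particular $N_0=1$. The following lemma is proved in Section \ref{seckey}.

\begin{lem}\label{key}
There is $c_0>0$ such that, uniformly over admissible $P,Q$, over $|\ell-\Lambda|\leq\log\Lambda$, and over $j\leq c_0\Lambda/\log\Lambda$,
\[
\E_n[N_j]=\frac{M^j}{j!}+O(n^{-1/100}).
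\]
\end{lem}

\subsection{Inclusion--Exclusion with Disjoint Arcs}
The numbers $N_j$ ignore all intersecting configurations. They nevertheless satisfy the usual Bonferroni bound.

\begin{prop}\label{sieve}
For every $\phi$, every choice of lifts, and every $k\geq1$,
\[
\Bigl|\mathbf 1\bigl[d(\hat P,\hat Q)>\ell\bigr]-\sum_{j=0}^k(-1)^jN_j\Bigr|\leq N_k .
\]
\end{prop}

The proof adapts Hatcher's surgery of arcs \cite{Ha}, organized as a dismantling as in \cite{HOP}. We must check that surgery can be done with short geodesic arcs.

\begin{proof}
If $d(\hat P,\hat Q)>\ell$, then $N_j=0$ for $j\geq1$ and there is nothing to prove. Otherwise, the sets counted by the $N_j$ form a nonempty finite flag complex. We show that it is contractible. Its augmented chain complex is then exact, so $(-1)^k\sum_{j\leq k}(-1)^jN_j$ is the dimension of a subspace of a space of dimension $N_k$, as required.

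Let $\alpha$ be a shortest path from $\hat P$ to $\hat Q$, ending at $y$. It is a vertex of the complex. We delete the vertices that cross $\alpha$, in the order of their last crossing with $\alpha$, beginning with those nearest to $y$. What remains is a cone with apex $\alpha$. It suffices to show that each vertex has a cone as its link at the time it is deleted.

Let $\beta$ be the next vertex, $x\in\hat P$ its initial point, and $p$ the last point of $\alpha$ at which $\beta$ crosses it. No remaining arc other than $\alpha$ meets the open segment $\alpha(p,y)$. Let $\omega$ be the broken path $\beta[x,p]\cup\alpha[p,y]$. Minimality of $\alpha$ gives $|\omega|\leq|\beta|$.

Lift $\omega$ to a path $\tilde\omega$ in $\HH$ with vertices $\tilde x,\tilde p,\tilde y$. Let $\tilde\beta,\tilde\alpha$ be the corresponding lifts of $\beta,\alpha$, and let $\Delta$ be the triangle spanned by the three vertices. Call the lifts of $\hat P\cup\hat Q$ \emph{marked}. Let $H$ be the convex hull of the marked points in $\Delta$, and set $\Omega=\Delta\setminus H$. By admissibility, $\tilde\omega$ meets $H$ only at its endpoints.

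The part of $\partial H$ facing $\tilde p$ is a chain of segments between marked points, running from $\tilde x$ to $\tilde y$. One of these segments, $e$, joins a lift of $\hat P$ to a lift of $\hat Q$. Let $\beta^*$ be its projection. Then $|\beta^*|\leq\diam\Delta<|\omega|\leq|\beta|$. We use the following observation.
\begin{quote}
$(*)$ A geodesic segment with marked endpoints that meets $\Omega$ also meets the interior of $\tilde\omega$.
\end{quote}
Indeed, starting from a point of $\Omega$, one of the two directions along the segment avoids the convex set $H$. In that direction the segment must leave $\Delta$, and it cannot do so through $[\tilde x,\tilde y]\subseteq H$. Note that any segment crossing the interior of $e$ transversally meets $\Omega$.

\emph{The interior of $\beta^*$ misses $\beta$.} By $(*)$, the only lift of $\beta$ meeting $\Omega$ is $\tilde\beta$, which meets $H$ only at $\tilde x$. So there is no transversal crossing. An overlap would force $\beta^*=\beta$ by admissibility, and their lengths differ.

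\emph{The interior of $\beta^*$ misses $\alpha[p,y]$.} By the previous paragraph, $\beta^*\neq\alpha$ and $p\notin\beta^*$. Suppose a translate $h\tilde\alpha[\tilde p,\tilde y]$ by a deck transformation of $X_\phi$ crosses $e$. Then $h\neq1$. Follow this segment into $\Omega$. It cannot return to $H$. It cannot meet the interior of $\tilde\omega$, because $\omega$ is simple. It therefore ends in $\Omega$, at the unmarked point $h\tilde p$. But then $h\tilde\beta$ meets $\Omega$, a contradiction.

Thus the interior of $\beta^*$ misses $\omega$. Applying $(*)$ to the lifts of $\beta^*$ shows that $\beta^*$ is simple. It is therefore a vertex of the complex, and it has not been deleted, since its interior misses $\alpha[p,y]$. It is adjacent to $\beta$. Every remaining neighbor of $\beta$ misses the interior of $\omega$, so by $(*)$ it equals $\beta^*$ or is adjacent to it. The link of $\beta$ is a cone with apex $\beta^*$.
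\end{proof}

\subsection{Proof of Theorem \ref{dist}}
Put $\mu=e^\ell/(4(g-1)n)$ and $k=\lfloor c_0\Lambda/\log\Lambda\rfloor$. By \eqref{lattice}, $M=|P||Q|\mu+o(1)$. Choose $c$ so small that $M\leq k/10$. Then $M^k/k!\leq(e/10)^k\leq e^{-k}$. Lemma \ref{key} and Proposition \ref{sieve} give
\begin{equation}\label{void}
\PP_n\bigl[d(\hat P,\hat Q)>\ell\bigr]=e^{-M}+O(e^{-k})=(1+o(1))e^{-|P||Q|\mu},
\end{equation}
uniformly over admissible pairs.

Average \eqref{void} over the positions of the points in $X$. With $|P|=|Q|=1$ we get $\E_n[\nu_\phi(\ell)]=(1+o(1))e^{-\mu}$. Next let $x_1,x_2,y_1,y_2$ be independent uniform points of a given $X_\phi$. By two applications of Cauchy--Schwarz, the probability that all four distances $d(x_i,y_j)$ exceed $\ell$ is at least $\nu_\phi(\ell)^4$. So the case $|P|=|Q|=2$ gives
\[
\E_n[\nu_\phi(\ell)^4]\leq(1+o(1))e^{-4\mu}.
\]
Hence $e^\mu\nu_\phi(\ell)$ has mean $1+o(1)$ and variance $o(1)$. \qed

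\subsection{Proof of Corollary \ref{gumbel} and of the Lower Bound}
For the corollary, take $\ell=\log n+s$ in Theorem \ref{dist} and use bounded convergence. For the lower bound in Theorem \ref{main}, take $e^\ell=cn\Lambda/\log\Lambda$. Then a.a.s.\ $\nu_\phi(\ell)>0$, so $\diam X_\phi>\ell$. \qed

\section{Proving the Upper Bound in Theorem \ref{main}}\label{secupper}
\subsection{Twisting a Cover}
Write $\sigma=\phi(a_1)$, $\tau=\phi(b_1)$ and $\rho=\phi(a_2)$. The Schreier graph of $\phi$ has an $s$-edge from $i$ to $i\phi(s)$ for each generator $s$. Let $G$ be its subgraph of $a_1$-edges and $a_2$-edges. Paths may traverse edges in either direction.

\begin{lem}\label{tv}
The law of $(\sigma,\rho)$ is within $O(1/n)$ of the uniform law on $S_n^2$ in total variation.
\end{lem}

\begin{proof}
Integrate out the other generators in \eqref{fourier} using Schur's lemma. The density of $(\sigma,\rho)$ is
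\[
\frac1{\zeta_n(2g-2)}\sum_\lambda d_\lambda^{3-2g}\chi_\lambda(\sigma)\chi_\lambda(\rho)\chi_\lambda(\sigma\rho).
\]
The two linear characters contribute $1$ each to the sum. By Cauchy--Schwarz, each product of three characters has $L^1$-norm at most $1$. The other terms thus have total norm at most $\zeta_n(1)-2=O(1/n)$.
\end{proof}

Set $J=\lceil\log_2\log_2\Lambda\rceil$ and $J'=J+2^{12}$. For a uniform permutation, the number of cycles with length in $[n\Lambda^{-5},n\Lambda^{-3}]$ has mean and variance $(2+o(1))\log\Lambda$. So a.a.s.\ $\sigma$ has at least $2J'$ such cycles. It also has a.a.s.\ at most $\Lambda$ fixed points. We restrict to such $\sigma$. By a rule depending only on $\sigma$, we \emph{select} $2J'$ of these cycles and split them into two \emph{batches} of size $J'$. Let $D\subseteq[n]$ be their union.

For a selected cycle $C$, let $\sigma_C$ act as $\sigma$ on $C$ and trivially elsewhere. Choose independent uniform $t_C\in\mathbb Z/|C|\mathbb Z$. Define $\phi^t$ by
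\[
\phi^t(b_1)=\tau\prod_C\sigma_C^{t_C},
\]
leaving the other generators unchanged. Since $\sigma_C$ commutes with $\sigma$, the image of $[a_1,b_1]$ is unchanged, so $\phi^t$ is a homomorphism. This is a discrete version of the twist flows of \cite{Go}.

For fixed $\sigma$ and $t$, twisting permutes the homomorphisms with $\phi(a_1)=\sigma$. Setting $\phi^t=\phi$ for the excluded $\sigma$, we conclude that \emph{$\phi^t$ is uniformly distributed}. Twisting changes only the $b_1$-edges that end in $D$. In particular it does not change $G$.

\subsection{Properties of the Graph \texorpdfstring{$G$}{G}}
By Lemma \ref{tv}, we may treat $\sigma,\rho$ as independent and uniform in this subsection. By Friedman's theorem \cite{Fr}, $G$ is a.a.s.\ an expander: each set $U$ of at most $n/2$ vertices has at least $c_1|U|$ neighbors outside $U$, for an absolute $c_1>0$.

Choose $r$ such that $m=2^r$ lies in $[\Lambda^7,2\Lambda^7)$. The \emph{leaves} of $x\in[n]$ are the $m$ points $xw$, where $w$ is a product of $r$ factors from $\{\rho,\sigma\rho\}$. They lie within distance $2r=O(\log\Lambda)$ of $x$ in $G$. To compute them, one evaluates $\rho$ at the $2m-2$ points $xw$ and $xw\sigma$, where $w$ has fewer than $r$ factors. Call a subset of $[n]$ \emph{free} if all these evaluation points, over all its elements, are distinct. Call $x$ free if $\{x\}$ is free.

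Fix $\sigma$ and a set of $h$ points, with $hm^2=o(n)$, and reveal the values of $\rho$ one at a time. Each value at a new point is uniform among at least $n-2mh$ possibilities. So for any property of the leaves,
\begin{equation}\label{iid}
\PP[\text{the set is free and the property holds}]\leq2^h\,\PP_{\mathrm{iid}}[\text{the property holds}],
\end{equation}
where under $\PP_{\mathrm{iid}}$ the $hm$ leaves are independent and uniform in $[n]$.

\begin{lem}\label{leaves}
A.a.s.\ at most $m^3$ points are not free, and every free point has a leaf in every selected cycle.
\end{lem}

\begin{proof}
Suppose $x\sigma\neq x$. A first repetition occurs when a newly revealed value $u$ is fixed by $\sigma$, or when $u$ or $u\sigma$ is already an evaluation point. This has probability $O(m/n)$ at each of $O(m)$ steps. The expected number of points that are not free is thus $O(m^2)$. For the second assertion, \eqref{iid} bounds the failure probability for one point and one cycle by $2(1-\Lambda^{-5})^m\leq2e^{-\Lambda^2}$.
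\end{proof}

The next lemma shows that one twist shrinks any small set of vertices considerably. Its proof passes to a sparse random subset before taking a union bound, a device used by Katz and Trevisan \cite{KT} for locally decodable codes. Define
\[
K_0=\frac{\Lambda}{20\log\Lambda},\qquad K_{j+1}=16\bigl\lceil\sqrt{K_j}\,\bigr\rceil .
\]
Then $1\leq K_j\leq K_0$ and $K_j\leq2^{10}K_0^{2^{-j}}$. In particular $K_J\leq2^{11}$.

\begin{lem}\label{sampler}
A.a.s.\ the following holds for every selected cycle $C$ and every $K\in\{K_0,\dots,K_{J-1}\}$. Put $q=\lceil\sqrt K\rceil$ and $\theta=n^{-1/(8q)}$, and let $S_x$ be the set of leaves of $x$ in $C$. For every $B\subseteq C$ with $|B|\leq n^{1-1/K}$,
\[
\PP_{x,t}\bigl[S_x\sigma^t\subseteq B\bigr]\leq2\theta,
\]
where $x\in[n]$ and $t\in\mathbb Z/|C|\mathbb Z$ are independent and uniform.
\end{lem}

\begin{proof}
Fix $\sigma$, $C$ and $K$. Put
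\[
s=|C|,\qquad\varepsilon=n^{-1/K},\qquad p=\Bigl(\frac{q^2}{\theta s}\Bigr)^{1/q},\qquad h=\lceil\theta^2n\rceil .
\]
We have $\varepsilon\leq\Lambda^{-20}$ and $n^{-1/8}\leq\theta\leq e^{-\sqrt\Lambda/8}$. Also $p\leq\theta^4$, since $\theta s/q^2\geq\sqrt n$, and $\varepsilon^{q/2}\leq\theta^4$, since $q^2\geq K$.

Say that $B'\subseteq C$ \emph{catches} $x$ if $|S_x|<q$, or if some $q$-element subset of $S_x$ has a translate, by a power of $\sigma$, inside $B'$. Suppose that $B$ violates the conclusion. Then more than $\theta n$ points $x$ satisfy $\PP_t[S_x\sigma^t\subseteq B]>\theta$. Call them exceptional.

Form $B'$ by keeping each element of $B$ independently with probability $p$. If $x$ is exceptional and $|S_x|\geq q$, then a fixed $q$-element subset of $S_x$ has at least $\theta s/q^2=p^{-q}$ pairwise disjoint translates in $B$. So each exceptional point is caught with probability at least $1-1/e>0.6$. Moreover $|B'|\leq10p\varepsilon n$ with probability at least $0.9$. Some $B'$ of at most this size therefore catches half of the exceptional points.

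Each point shares an evaluation point with at most $4m^2$ others. On the event of Lemma \ref{leaves}, a greedy choice thus gives a free set of $h$ points, all caught by $B'$.

We show that such a configuration is unlikely. Fix $B'$ with $|B'|\leq10p\varepsilon n$. For $m$ independent uniform leaves, the probability that fewer than $q$ lie in $C$, or that $q$ of them have a common translate in $B'$, is at most
\[
e^{-\Lambda^2/8}+s\,m^q(10p\varepsilon)^q=e^{-\Lambda^2/8}+\frac{q^2(10m\varepsilon)^q}{\theta}\leq e^{-\Lambda^2/8}+\frac{\varepsilon^{q/2}}{\theta}\leq2\theta^3 .
\]
The leaves of a free point are distinct. By \eqref{iid}, the probability that some such $B'$ catches a free set of size $h$ is therefore at most
\[
(n+1)^{10p\varepsilon n}\Bigl(\frac{en}{h}\Bigr)^h(4\theta^3)^h\leq e^{20\theta^4n\Lambda}(4e\theta)^h\leq e^{-h}\leq e^{-n^{3/4}} .
\]
Sum over $C$ and $K$.
\end{proof}

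\subsection{Proof of the Upper Bound and of Corollary \ref{arith}}
Fix $\phi$ for which $G$ is an expander and Lemmas \ref{leaves} and \ref{sampler} hold. For now, only the twists are random.

\begin{prop}\label{spread}
Fix a batch and a set $U\subseteq[n]$ with $|U|\geq n/2$. With probability $1-o(1)$, uniformly in $U$ and $\phi$, every vertex is joined to $U$ by a path of $O(J\log\Lambda)$ edges. Each of these is an edge of $G$ or a $b_1$-edge of $\phi^t$ ending in the batch.
\end{prop}

\begin{proof}
Let the batch be $C_1,\dots,C_{J'}$. By expansion, a neighborhood $U_0$ of $U$ in $G$ of radius $O(\log\Lambda)$ misses at most $n\Lambda^{-20}=n^{1-1/K_0}$ vertices. For $j<J$, let $U_{j+1}$ consist of the points $x$ with a leaf $u\in C_{j+1}$ such that the $b_1$-edge of $\phi^t$ ending at $u$ starts in $U_j$. Points of $U_{j+1}$ are within $2r+1$ steps of $U_j$. The set $U_j$ depends only on the first $j$ twists.

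Condition on these twists, and suppose that $U_j$ misses at most $n^{1-1/K_j}$ vertices. Put
\[
B=\{u\in C_{j+1}:u\tau^{-1}\notin U_j\},
\]
and write $t$ for the next twist. The $b_1$-edge ending at $u\in C_{j+1}$ starts at $u\sigma^{-t}\tau^{-1}$. So $x\notin U_{j+1}$ exactly when $S_x\sigma^{-t}\subseteq B$. By Lemma \ref{sampler} and Markov's inequality, $U_{j+1}$ misses at most $\theta^{1/2}n=n^{1-1/K_{j+1}}$ vertices, except with probability $2\theta^{1/2}\leq2e^{-\sqrt\Lambda/16}$.

Hence, with probability $1-o(1)$, the set $U_J$ misses at most $n^{1-2^{-11}}$ vertices. Condition on this. For a free point $x$, choose a leaf in each of the $2^{12}$ unused cycles. The $b_1$-edges ending at these leaves have independent starting points, each uniform in a set of size at least $n\Lambda^{-5}$. They all miss $U_J$ with probability at most
\[
\bigl(\Lambda^5n^{-2^{-11}}\bigr)^{2^{12}}=n^{-2+o(1)} .
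\]
A union bound handles all free points. Finally, at most $m^3$ points are not free, so by expansion every point is within $O(\log\Lambda)$ of a free one.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{main}]
Let $\ell=\Lambda+\log\Lambda$. Apply Theorem \ref{dist} at length $\Lambda+\frac12\log\Lambda$. The tiles have equal area and bounded diameter, so a.a.s.\ $d(o_i,o_j)\leq\ell$ for all but $o(n^2)$ pairs $(i,j)$. Assume that our fixed $\phi$ has this property too.

There are $O(n\Lambda)$ elements $\gamma$ with $\|\gamma\|\leq\ell$. Fix a word of length $O(\Lambda)$ for each. Call $(i,j)$ \emph{safe} if one of these words traces a path from $i$ to $j$ in the Schreier graph of $\phi$ that uses no $b_1$-edge ending in $D$. By \eqref{metric}, a safe pair satisfies $d(o_i,o_j)\leq\ell$ in every $X_{\phi^t}$.

For a given word and position in it, at most $|D|$ starting points lead to such an edge at that position. The number of paths that use one is therefore
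\[
O(n\Lambda\cdot\Lambda\cdot|D|)=O(J'n^2/\Lambda)=o(n^2).
\]
So all but $o(n^2)$ pairs are safe. In particular, for all but $o(n)$ values of $i$, the set $V_i=\{j:(i,j)\text{ is safe}\}$ has at least $n/2$ elements.

Apply Proposition \ref{spread} with the first batch to each such $V_i$. Let $U$ be the set of $i$ for which its conclusion holds. This set depends only on the first batch of twists. By Markov's inequality, $|U|\geq n/2$ with probability $1-o(1)$. Now apply Proposition \ref{spread} to $U$ with the second batch.

With probability $1-o(1)$, we can then join any $x,y\in[n]$ as follows. Go from $x$ to some $i\in U$ in $O(J\log\Lambda)$ steps, and from $y$ to some $j\in V_i$ in $O(J\log\Lambda)$ steps. Since $(i,j)$ is safe,
\[
\diam X_{\phi^t}\leq\ell+O(J\log\Lambda)=\log n+O(\log\log n\cdot\log\log\log n).
\]
As $\phi^t$ is uniformly distributed, the theorem follows.
\end{proof}

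\begin{proof}[Proof of Corollary \ref{arith}]
Let $X$ be an arithmetic surface of genus $2$, such as the Bolza surface. Its connected covers of degree $h-1$ are arithmetic of genus $h$. Apply Theorem \ref{main}.
\end{proof}

\section{Proving Lemma \ref{key}}\label{seckey}
\subsection{Outline of the Proof}
For $I\subseteq\A$ with $|I|=j$, let $\Theta_I$ be the abstract bipartite graph with vertex set $P\cup Q$ and edge set $I$. It comes with a map to $X$. Put $v=|P\cup Q|$, so that $\chi(\Theta_I)=v-j$. Let $\Ev_I$ be the event that $\Theta_I$ has an injective lift to $X_\phi$ with vertex set $\hat P\cup\hat Q$. Then
\begin{equation}\label{sum}
\E_n[N_j]=\sum_{|I|=j}\PP_n[\Ev_I],\qquad
\PP_n[\Ev_I]=n^{-v}\,\E_n[\#\text{injective lifts of }\Theta_I].
\end{equation}
There are three steps.
\begin{enumerate}
\item For fixed $I$, a resolution bounds the order of $\PP_n[\Ev_I]$ as $n\to\infty$. For generic $I$ it gives $\PP_n[\Ev_I]\sim n^{-j}$, as independence predicts.
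\item The polynomial method makes these estimates uniform in $I$.
\item A count shows that the remaining sets $I$ contribute little.
\end{enumerate}

\subsection{Additional Background}
\subsubsection{Background for step 1}
Here $\ell$ is a fixed large number. Two geodesic segments in $\HH$ \emph{run together} if one has a subsegment of length $\ell/20$ within distance $1$ of the other.

\begin{defn}
A set $I\subseteq\A$ is \emph{generic} if its arcs have length at least $0.9\ell$, and no two distinct lifts to $\HH$ of arcs of $I$ run together. This includes two lifts of the same arc.
\end{defn}

The \emph{middle part} of an edge is what remains after removing length $\ell/10$ from each end.

\begin{lem}\label{tree}
Let $I$ be generic, and let $\mathcal T$ be the universal cover of a component of $\Theta_I$. The lifted map $\mathcal T\to\HH$ is injective. The endpoints of a reduced path with at least three edges are more than $\ell$ apart. A bi-infinite reduced path has two limit points, and the geodesic between them passes within $1/2$ of every point of the middle parts of its edges.
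\end{lem}

\begin{proof}
Two edges at a common vertex do not run together, so their angle is at least a constant times $e^{-\ell/20}$. Their midpoints are at least $0.45\ell$ from the vertex. Their perpendicular bisectors therefore bound disjoint half-planes, at distance at least $0.9\ell-0.1\ell-O(1)>0.7\ell$ from each other.

Along a reduced path, the bisectors are thus nested and spaced more than $0.7\ell$ apart. This gives the distance bound and the limit points. The half-edges at a vertex lie in the region cut out by their bisectors. These regions have disjoint interiors, which gives injectivity.

Finally, from an endpoint of an edge, the limit point beyond it is seen within angle $O(e^{-0.45\ell})$ of the next edge. Its direction thus makes an angle at least a constant times $e^{-\ell/20}$ with the given edge. So the geodesic between the limit points is within $1/2$ of that edge, except within $\ell/20+O(1)$ of its ends.
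\end{proof}

Consider all injective lifts of $\Theta_I$ to covers $W'$ of $X$ of finite type that meet every component of $W'$. Let $u(I)$ be the maximum of $0$ and of the numbers $\chi(W')-\chi(\Theta_I)$. Since $W'$ has at most $v$ components, $u(I)\leq j$.

For such a lift, let $\Nb$ be a regular neighborhood of $\Theta_I$. Call the closures of the components of $W'\setminus\Nb$ \emph{regions}. Then
\begin{equation}\label{euler}
\chi(W')=\chi(\Theta_I)+\sum_{\text{regions }F}\chi(F),
\end{equation}
and only discs contribute positively.

\begin{prop}\label{lead}
For fixed $I$ we have $\PP_n[\Ev_I]=O_I(n^{u(I)-j})$. If $I$ is generic, then $u(I)=0$ and
\[
\PP_n[\Ev_I]=n^{-j}+O_I(n^{-j-1}).
\]
\end{prop}

\begin{proof}
Lift each component of $\Theta_I$ to the cover associated with the image of its fundamental group. Let $W$ be the disjoint union of these covers. Let $Y\subseteq W$ be the union of the closed $2$-cells that meet the image of $\Theta_I$. Lifts of $\Theta_I$ to a cover correspond bijectively to morphisms from $Y$ to that cover.

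Take the resolution of $Y$ from Theorem \ref{res}, with $\chi_0=\chi(\Theta_I)$. By \eqref{sum},
\begin{equation}\label{expand}
\PP_n[\Ev_I]=n^{-v}\sum_f\E^{\mathrm{emb}}_{Z_f}(n),
\end{equation}
where the sum is over those $f$ for which $\Theta_I\to Y\to Z_f$ is injective. For these $f$, the graph $\Theta_I$ embeds in $W(Z_f)$ and meets every component. This proves the first assertion.

Now let $I$ be generic, and consider an embedding in some $W'$ as above. By Lemma \ref{tree}, each component of $\Theta_I$ is $\pi_1$-injective. A null-homotopic boundary circle of $\Nb$ must therefore bound a disc component of $\Nb$. As $W'$ has no spherical component, no region is a disc or a compact annulus with null-homotopic boundary.

Suppose a region is a compact annulus with essential boundary. Lift it to a strip in $\HH$. Its two sides give bi-infinite reduced paths, with the same limit points, in the forest covering $\Theta_I\subseteq W'$. By Lemma \ref{tree}, the middle parts of either path follow their common geodesic. These parts have length at least $0.7\ell$, and the gaps between them have length at most $\ell/5+1$. Each edge of the first path thus runs together with an edge of the second, and by genericity equals it. The two boundary circles are then freely homotopic within one component of $\Nb$. That component is an annulus, so $W'$ contains a torus, which is impossible.

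By \eqref{euler}, $\chi(W')\leq\chi(\Theta_I)$, with equality only if all regions are half-open annuli. In that case $W'$ deformation retracts to $\Theta_I$, and the natural map $W\to W'$ is an isomorphism. So each term of \eqref{expand} with $\cg(Z_f)=\chi(\Theta_I)$ gives a factorization of the inclusion $Y\subseteq W$.

Exactly one element of the resolution gives such a factorization. It does occur in \eqref{expand}, because $\Theta_I$ embeds in $W$ by Lemma \ref{tree}. It has $\cg(Z_f)=\chi(\Theta_I)$, and hence $a_0(Z_f)=1$.
\end{proof}

\subsubsection{Background for step 2}
Let $T_1,\dots,T_v$ be connected subsets of the Cayley graph of $\Gamma$, each containing $1$, with $\sum|T_i|\leq L$. Let $x_1,\dots,x_v\in[n]$ be independent and uniform. An \emph{event of size $L$} is an event specified by a list of allowed patterns of equalities among the points $x_i\phi(\gamma)$, $\gamma\in T_i$. It makes sense for every $n$.

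An arc of length at most $\ell$ meets $O(\ell)$ tiles. The labels of these tiles in $X_\phi$ determine its lift. Thus $\Ev_I$ is an event of size $O(j\ell+1)$.

The following proposition uses the truncation of \cite{MP} and the polynomial method of \cite{CGTV}. These were combined in \cite{MPvH} for the fixed points of one element. We include a proof of the version we need.

\begin{prop}\label{effective}
There is $A_0=A_0(g)$ with the following property. Let $\Ev$ be an event of size $L\geq2$, and let $0\leq q\leq L$ be an integer. Suppose that $\PP_n[\Ev]=an^{-q}+O_{\Ev}(n^{-q-1})$, where $a$ may be $0$. Then for all $n\geq L^{A_0}$,
\[
\bigl|\PP_n[\Ev]-an^{-q}\bigr|\leq(L^{A_0}/n)^{q+1}.
\]
\end{prop}

\begin{proof}
Spanning trees of the $T_i$ define $\Ev$ for arbitrary $2g$-tuples of permutations. We use \eqref{fourier} with $T=\mathbf 1_{\Ev}$.

\emph{Truncation.} Condition on the $x_i$ and on the at most $L$ values of the permutations that are read along the trees. This decides $\Ev$. The generators remain independent, each uniform on a coset of a copy of $S_{n-l}$ for some $l\leq L$.

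Realize $\chi_\lambda$ by real orthogonal matrices $\pi_\lambda$. Its restriction to $S_{n-l}$ has at most $n^L$ irreducible summands. By Frobenius reciprocity, each has dimension $d_\nu\geq n^{-L}d_\lambda$. For one generator $s$, Schur orthogonality expresses the conditional expectation of $\pi_\lambda(s)_{i_1i_2}\pi_\lambda(s)_{i_3i_4}$ as
\[
\sum d_\nu^{-1}U_{i_1i_3}V_{i_2i_4}.
\]
The sum is over the at most $n^{2L}$ pairs of isomorphic summands, and the matrices $U,V$ have operator norm at most $1$.

Substitute this into $\chi_\lambda(R)$ for all $2g$ generators. The summation indices sit at the corners of the $4g$-gon. Each matrix $U$ or $V$ joins two corners that are adjacent around the single vertex of $X$. The sum over the indices is therefore a single trace, of modulus at most $d_\lambda$. Hence
\begin{equation}\label{term}
d_\lambda\bigl|\E[\mathbf 1_{\Ev}\chi_\lambda(R)]\bigr|\leq n^{6gL}d_\lambda^{2-2g}\leq n^{6gL}d_\lambda^{-2}.
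\end{equation}

Put $b_0=(6g+1)L+1$. By Lemma \ref{char}(1), the at most $2^b$ partitions with $\lambda_1=n-b$, where $b<n/4$, contribute at most $(2b/n)^{2b}$ to $\sum d_\lambda^{-2}$. This is at most $n^{-b}$ for $b\leq n^{1/3}$, and at most $4^{-b}$ otherwise. Those with $\lambda_1'\leq\lambda_1\leq3n/4$ contribute at most $e^{O(\sqrt n)}2^{-n/4}$. So for large $n\geq b_0^4$,
\[
\sum_{\lambda_1,\lambda'_1<n-b_0}d_\lambda^{-2}\leq n^{-b_0}.
\]
Since $R$ evaluates to an even permutation, $\lambda$ and $\lambda'$ contribute equally to \eqref{fourier}. Together with \eqref{term}, this gives
\begin{equation}\label{trunc}
\tfrac12\zeta_n(2g-2)\,\PP_n[\Ev]=\Psi(n)+O(n^{-L-1}),\qquad
\Psi(n)=\sum_{\lambda_1\geq n-b_0}d_\lambda\E[\mathbf 1_{\Ev}\chi_\lambda(R)].
\end{equation}

\emph{Rationality.} Expand the characters in $\Psi$ by Lemma \ref{char}(2), which also shows that their degrees are polynomials in $n$. Each resulting expectation counts maps into the random Schreier graph from the trees together with cycles reading powers of $R$. These have at most $L'=L+4gb_0$ vertices in total. Group the maps by their image. An image with $V$ vertices and $E_s$ edges labeled $s$ contributes
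\[
n^{-v}\frac{(n)_V}{\prod_s(n)_{E_s}},\qquad\text{where }(n)_i=n(n-1)\cdots(n-i+1).
\]
So for $n\geq2L'$, the function $\Psi$ is rational with denominator $n^v((n)_{L'})^{2g}$. It is bounded by \eqref{trunc}. Therefore
\[
\Psi(n)=\frac{p(1/n)}{\prod_{i<L'}(1-i/n)^{2g}}
\]
for a polynomial $p$ of degree at most $d=v+2gL'=O(L)$.

\emph{Derivatives.} Choose an integer $n_0=L^{O(1)}$ such that $n_0\geq4d^2$ and the preceding estimates hold for $n\geq n_0$. Then $p(1/n)=O(1)$ for these $n$. Every point of $[0,1/n_0]$ is within $n_0^{-2}$ of one of these points $1/n$. In the supremum norm on this interval, Markov's inequality for polynomials gives $\|p'\|\leq2d^2n_0\|p\|$. Hence $\|p\|\leq O(1)+\frac12\|p\|$, and iteration gives
\[
\|p^{(i)}\|=O\bigl((2d^2n_0)^i\bigr)\qquad(i\geq0).
\]
By the hypothesis and \eqref{trunc}, $p(z)-az^q$ is divisible by $z^{q+1}$. Taylor's theorem now yields
\[
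|a|\leq L^{O(q+1)},\qquad|p(1/n)-an^{-q}|\leq(L^{O(1)}/n)^{q+1}.
\]
Both $\frac12\zeta_n(2g-2)$ and $\prod_{i<L'}(1-i/n)^{2g}$ are $1+O(L^2/n)$, so the result follows from \eqref{trunc}.
\end{proof}

\subsubsection{Background for step 3}
We return to the range $|\ell-\Lambda|\leq\log\Lambda$ and $1\leq j\leq\Lambda$. By \eqref{lattice}, $|\A|=O(n\Lambda)$.

\begin{lem}\label{nongeneric}
At most $\Lambda^{O(j)}n^{j-1/80}$ subsets of $\A$ of size $j$ are not generic.
\end{lem}

\begin{proof}
There are $O(e^{0.9\ell})$ arcs shorter than $0.9\ell$. To count the other failures, cut an arc into boundedly many pieces. Record the length of each piece up to $O(1)$, and the relative position of the tiles containing its ends. These data determine the arc up to $O(1)$ choices. A piece of length $w$ has $O(e^w)$ possible relative positions. It has only $O(1)$ if it stays within bounded distance of a translate of a known piece. Thus at most $\ell^{O(1)}e^{\ell-\ell/20}$ arcs have a lift that runs together with a lift of a given arc.

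It remains to count arcs with a lift $\tilde e$ that runs together with $\gamma\tilde e$ for some $\gamma\neq1$. Put $w=\ell/80$ and parametrize by arc length. For some $t,t'$ and some sign,
\[
d\bigl(\tilde e(t+s),\gamma\tilde e(t'\pm s)\bigr)=O(1)\qquad(0\leq s\leq4w).
\]
If the sign is negative, or if $|t-t'|\geq w$, then two pieces of length $w$ with disjoint interiors correspond to each other. This saves a factor $e^w$ in the count.

Otherwise $\gamma$ moves both $\tilde e(t')$ and $\tilde e(t'+4w)$ by at most $w+O(1)$. Translation lengths in $\Gamma$ are bounded below, so both points lie within $w/2+O(1)$ of the axis of $\gamma$. Given the tile of the first point, there are $O(e^w)$ choices of $\gamma$, and then $O(\ell e^{w/2})$ choices for the tile of the second. This replaces the $O(e^{4w})$ choices for that piece.

In all, there are at most $\ell^{O(1)}e^{\ell-w}$ such arcs. Choosing the remaining arcs of the set freely proves the lemma.
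\end{proof}

\begin{lem}\label{discs}
For $u\geq1$, at most $\Lambda^{O(j)}n^{j-u-1/80}$ sets $I\subseteq\A$ of size $j$ have $u(I)=u$.
\end{lem}

\begin{proof}
Choose an embedding $\Theta_I\subseteq W'$ attaining $u(I)$. Let $I_1$ consist of the arcs in those components of $W'$ whose regions are all discs, and put $I_2=I\setminus I_1$. Let $f_1$ and $f_2$ be the numbers of disc regions in these components and in the others. By \eqref{euler}, $f_1+f_2\geq u$.

The components of the first kind are closed and have negative Euler characteristic. Euler's formula shows that their total degree over $X$ is at most $j$, and that $|I_1|\geq f_1+1$ if there are any. There are $j^{O(j)}$ covers of degree at most $j$.

Triangulate $X$ by $O(1)$ geodesic triangles of bounded size, with $P\cup Q$ among the vertices and no vertex in the interior of an arc of $\A$. Lift this triangulation to the cover, where it has $O(j)$ triangles. A system of disjoint simple arcs is determined by the edges that belong to it and, in each triangle, the numbers of segments of each of six types. (A segment cuts off a corner or joins a vertex to the opposite side. This is the coding used in \cite{BS}.) Each number is $O(j\ell)$. So there are only $\Lambda^{O(j)}$ possibilities for $I_1$.

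In the other components, consider the graph whose vertices are the regions and whose edges are dual to the arcs. Choose a forest in it, rooted at the regions that are not discs, and reaching every disc. Each disc then has a \emph{parent arc}, which occurs exactly once on its boundary. Let $I'$ be $I_2$ with the $f_2$ parent arcs removed.

A parent arc is the unique geodesic homotopic to the rest of the boundary of its disc. Working from the leaves of the forest, we recover $I_2$ from $I'$ and the boundary words of the discs. These words have total length at most $2j$, so they account for $j^{O(j)}$ choices.

If $I_1\neq\emptyset$, then $|I'|=j-|I_1|-f_2\leq j-u-1$, which gives the bound. If $I_1=\emptyset$, then $f_2\geq u\geq1$. Take a disc that is a leaf of the forest. Its parent arc is homotopic to a reduced path in $\Theta_{I'}$. This path has an odd number of edges, and it cannot have just one, since distinct arcs are not homotopic. Yet the endpoints of its lift are at most $\ell$ apart. By Lemma \ref{tree}, $I'$ is not generic. As $|I'|\leq j-u$, Lemma \ref{nongeneric} finishes the proof.
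\end{proof}

\subsection{The Proof}
\begin{proof}[Proof of Lemma \ref{key}]
The case $j=0$ is trivial. Let $1\leq j\leq\Lambda$. Each $\Ev_I$ with $|I|=j$ is an event of size $L=\lceil\Lambda^3\rceil$. Keeping $I$ and $\ell$ fixed and letting the degree of the cover tend to infinity, Proposition \ref{lead} verifies the hypothesis of Proposition \ref{effective}. We apply its conclusion in the given degree $n$, which exceeds $L^{A_0}$.

For generic $I$, taking $q=j$ and $a=1$ gives
\[
\bigl|\PP_n[\Ev_I]-n^{-j}\bigr|\leq\Lambda^{O(j)}n^{-j-1}.
\]
For arbitrary $I$, taking $q=j-u(I)-1$ and $a=0$ gives
\[
\PP_n[\Ev_I]\leq\Lambda^{O(j)}n^{u(I)-j}.
\]
This bound holds trivially when $u(I)=j$.

By Lemma \ref{nongeneric} for $u(I)=0$, and Lemma \ref{discs} for $u(I)\geq1$, the sets that are not generic contribute at most $\Lambda^{O(j)}n^{-1/80}$ to \eqref{sum}. Therefore
\[
\E_n[N_j]=\binom{|\A|}{j}n^{-j}+O\bigl(\Lambda^{O(j)}n^{-1/80}\bigr)=\frac{M^j}{j!}+O\bigl(\Lambda^{O(j)}n^{-1/80}\bigr).
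\]
For $j\leq c_0\Lambda/\log\Lambda$ we have $\Lambda^{O(j)}\leq n^{O(c_0)}$. The error is thus $O(n^{-1/100})$ once $c_0$ is small enough.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BS} J. S. Birman and C. Series, Geodesics with bounded intersection number on surfaces are sparsely distributed, \emph{Topology} 24 (1985).

\bibitem{BV} B. Bollob\'as and W. Fernandez de la Vega, The diameter of random regular graphs, \emph{Combinatorica} 2 (1982).

\bibitem{BCP1} T. Budzinski, N. Curien and B. Petri, On the minimal diameter of closed hyperbolic surfaces, \emph{Duke Math. J.} 170 (2021).

\bibitem{BCP2} T. Budzinski, N. Curien and B. Petri, The diameter of random Bely\u{\i} surfaces, \emph{Algebr. Geom. Topol.} 21 (2021).

\bibitem{CL} Y. Cai and Q. Luo, On the minimal diameter of finite covers, arXiv:2608.12887.

\bibitem{CGTV} C.-F. Chen, J. Garza-Vargas, J. A. Tropp and R. van Handel, A new approach to strong convergence, arXiv:2405.16026.

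\bibitem{Fr} J. Friedman, A proof of Alon's second eigenvalue conjecture and related problems, \emph{Mem. Amer. Math. Soc.} 195 (2008).

\bibitem{Go} W. M. Goldman, Invariant functions on Lie groups and Hamiltonian flows of surface group representations, \emph{Invent. Math.} 85 (1986).

\bibitem{GK} K. Golubev and A. Kamber, Cutoff on hyperbolic surfaces, \emph{Geom. Dedicata} 203 (2019).

\bibitem{Ha} A. Hatcher, On triangulations of surfaces, \emph{Topology Appl.} 40 (1991).

\bibitem{HOP} S. Hensel, D. Osajda and P. Przytycki, Realisation and dismantlability, \emph{Geom. Topol.} 18 (2014).

\bibitem{HMT} W. Hide, D. Macera and J. Thomas, Spectral gap with polynomial rate for random covering surfaces, preprint, 2025.

\bibitem{KT} J. Katz and L. Trevisan, On the efficiency of local decoding procedures for error-correcting codes, \emph{Proc. 32nd ACM STOC} (2000).

\bibitem{LP} P. D. Lax and R. S. Phillips, The asymptotic distribution of lattice points in Euclidean and non-Euclidean spaces, \emph{J. Funct. Anal.} 46 (1982).

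\bibitem{LS} M. W. Liebeck and A. Shalev, Fuchsian groups, coverings of Riemann surfaces, subgroup growth, random quotients and random walks, \emph{J. Algebra} 276 (2004).

\bibitem{MNP} M. Magee, F. Naud and D. Puder, A random cover of a compact hyperbolic surface has relative spectral gap $\frac3{16}-\varepsilon$, \emph{Geom. Funct. Anal.} 32 (2022).

\bibitem{MP} M. Magee and D. Puder, The asymptotic statistics of random covering surfaces, \emph{Forum Math. Pi} 11 (2023), e15.

\bibitem{MPvH} M. Magee, D. Puder and R. van Handel, Strong convergence of uniformly random permutation representations of surface groups, arXiv:2504.08988.

\bibitem{Mao} Y. Maoz, Asymptotic independence for random permutations from surface groups, arXiv:2310.18637.

\bibitem{Mat} J. Mathien, Diameter of a new model of random hyperbolic surfaces, arXiv:2403.01925.

\bibitem{Mir} M. Mirzakhani, Growth of Weil--Petersson volumes and random hyperbolic surfaces of large genus, \emph{J. Differential Geom.} 94 (2013).

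\bibitem{MS} T. W. M\"uller and J.-C. Schlage-Puchta, Character theory of symmetric groups, subgroup growth of Fuchsian groups, and random walks, \emph{Adv. Math.} 213 (2007); arXiv:math/0305260.

\bibitem{Pe} B. Petri, Bass notes of random hyperbolic surfaces of large genus, arXiv:2607.06331.

\bibitem{PZ} D. Puder and T. Zimhoni, Local statistics of random permutations from free products, \emph{Int. Math. Res. Not.} (2024); arXiv:2203.12250.

\bibitem{Sa} N. T. Sardari, Diameter of Ramanujan graphs and random Cayley graphs, \emph{Combinatorica} 39 (2019).

\end{thebibliography}

\end{document}
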